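# Uniform boundedness of rational periods for birational maps of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the period of a rational periodic point of a plane Cremona transformation over a number field is bounded in terms of the degree of the map and the degree of the field. The same holds in every algebraic family of birational maps of surfaces.

The arithmetic input is Vojta's height inequality with empty boundary, established in a recent preprint of OpenAI. The new ingredient is geometric. It is a lower bound for the relative canonical class of a family of loxodromic Cremona maps, obtained from a weak del Pezzo surface attached to the axis of the map.

**Contents.** 1. Introduction. 2. Minimal systems. 3. Loxodromic maps. 4. Lower bound for the relative canonical class. 5. From geometry to heights. 6. Back to periodic points.

## 1. Introduction

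We study the rational periodic points of birational transformations of surfaces. The uniform boundedness conjecture of P. Morton and J. Silverman [MS] concerns endomorphisms of projective space, but its question on periods makes sense for any family of rational maps. For Hénon maps, it was taken up by P. Ingram [Ing]. We answer it for the whole Cremona group of the plane.

A point $x$ is *periodic* for $f$ if $x,f(x),f^2(x),\dots$ avoid the indeterminacy locus of $f$ and the sequence returns to $x$. Nothing is required of $f^{-1}$.

**Theorem A** (*infra* Corollary 6.3). *For all $d,D\ge1$, there exists $N$ with the following property. Let $L$ be a number field of degree at most $D$ and $f\colon\mathbf P^2\dashrightarrow\mathbf P^2$ a birational map of degree at most $d$ defined over $L$. Then every periodic point of $f$ in $\mathbf P^2(L)$ has period at most $N$.*

This is a special case of a statement about arbitrary surfaces.

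**Theorem B** (*infra* Theorem 6.2). *Let $\mathcal S\to B$ be a smooth morphism of varieties over a number field, with geometrically connected fibres of dimension 2. Let $U\subset\mathcal S$ be an open set meeting every fibre and $f\colon U\to\mathcal S$ a $B$-morphism that is birational on every fibre. For each $D\geq 1$, the cycles of $f$ formed by points of degree at most $D$ have bounded length.*

Both theorems depend on Vojta's inequality, which we use as a black box. The reader who prefers not to rely on the recent preprint [OAI] may read them as consequences of Vojta's conjecture [Voj]. Sections 2 to 4 do not use it. The bounds are ineffective.

### 1.1. Ingredients

For a number field $L$, set $d(L)=\log|\mathrm{Disc}\,L|/[L:\mathbf Q]$. We quote [OAI, Theorem A] in the form recorded by L. Zhang and W. Zhang in [ZZ, Theorem $V_0$].

**Vojta's inequality.** *Let $W$ be a smooth geometrically integral projective variety over a number field $L$ and $A$ an ample divisor on $W$. For $D\ge1$ and $\varepsilon>0$, we have*
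$$h_{K_W}(P)\le d(L(P))+\varepsilon h_A(P)+O(1)$$
*for all points $P$ with $[L(P):L]\le D$ outside a proper closed subset of $W$.*

We also need two geometric results. Let $X\to B$ be a surjective morphism of projective varieties with geometrically integral generic fibre, and let $F/E$ be the extension of function fields. A *semistable model* is a flat morphism $Y\to B'$ of projective varieties, mapping to $X\to B$, such that:

- $B'$ is smooth, its function field $E'$ is finite over $E$, and that of $Y$ is $F\otimes_EE'$;
- the fibres are reduced;
- all the fibre powers $Y^N_{B'}$ are Gorenstein with canonical singularities.

**Weak semistable reduction** ([AK, Theorem 0.3 and §6]). *Semistable models exist, and can be chosen to dominate any given projective model of $F$.*

**Weak positivity** ([Vie, Lemma 5.1]). *Let $\pi\colon Y\to B$ be a surjective morphism of smooth projective varieties and $M$ a semiample $\mathbf Q$-divisor on $Y$ with simple normal crossing support. Then $\pi_*\mathcal O(K_{Y/B}+\lceil M\rceil)$ is weakly positive. In particular, its determinant is pseudo-effective.*

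### 1.2. Strategy of the proof of Theorem B

Suppose that the periods are unbounded. Taking a Zariski closure, we obtain a family $X\to B$ and a map $f$ of infinite order whose cycles of bounded degree are dense. We reach a contradiction in three steps.

▶ **Step 1: reduction to a minimal system.**

We replace $f$ by a quotient of infinite order and least dimension. This removes both invariant fibrations and superfluous parameters. The main case is then that of a family of rational surfaces on which $f$ is *loxodromic*, meaning that its degrees grow exponentially. We show that the points of a cycle above $b\in B$ have height $O(h(b))$ and do not lie on a curve of bounded degree.

▶ **Step 2: geometric lower bound.**

A loxodromic map has an axis in the Picard–Manin space, spanned by two nef eigenclasses $\theta^\pm$. These classes are usually irrational and may have infinitely many base points, so they do not define linear systems. The minimal model program nevertheless finds a point of the axis with an integral trace.

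**Proposition C** (*infra* Proposition 3.3). *For a loxodromic map of a rational surface, there are a smooth model $Z$ and a positive combination $\theta$ of $\theta^+$ and $\theta^-$ whose trace on $Z$ is $-K_Z$ and whose multiplicities above $Z$ are all less than 1.*

We apply weak positivity to a subsystem of a multiple of $-K_Z$, and obtain the main geometric result of this text. Let $H$ be a sufficiently ample divisor on $X$.

**Theorem D** (*infra* Theorem 4.4). *For a minimal family of loxodromic maps of rational surfaces, there exists $c>0$ with the following property. For every $\varepsilon>0$, there are a semistable model $Y\to B'$ and finitely many rationals $\varepsilon_n\ge0$, of sum at most $\varepsilon$, such that*
$$K_{Y/B'}+\sum_n\varepsilon_n\,(f^n)^*H-cH$$
*is $\mathbf Q$-linearly equivalent to an effective divisor.*

It is essential that $c$ does not depend on $\varepsilon$.

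▶ **Step 3: from geometry to heights.**

Along a cycle, the heights attached to the divisors $(f^n)^*H$ are $O(h(b))$, uniformly in $n$. Theorem D therefore forces $h_{K_{Y/B'}}\gg h(b)$. Vojta's inequality on a high fibre power confines such points to a curve of bounded degree, contrary to Step 1.

### 1.3. Applications

By Theorem A and Bézout's theorem, the number of rational periodic points of a Hénon map is bounded in terms of the degrees of the map and of the field. Theorem B bounds the rational periods in any algebraic family of automorphisms of K3 surfaces, such as the one studied in [Sil91]. Applied to translations, it bounds the torsion of principally polarized abelian surfaces over number fields of bounded degree.

These three examples carry canonical heights that are well understood. The main point of our proof is that it needs no such height for a Cremona map.

### 1.4. Other approaches

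Reduction modulo a prime bounds the periods for a fixed endomorphism of a proper variety (N. Fakhruddin [Fak]) and for integral points of polynomial maps (J. P. Whang [Wha]). Ingram's bounds for Hénon maps [Ing] depend on the number of bad places. N. Looper [Loo] deduced uniform boundedness for polynomials in one variable from a higher-dimensional form of the $abc$ conjecture. Over complex function fields, uniform results are known for abelian varieties (N. Looper and J. W. Yap [LY]) and for one-parameter families of endomorphisms of $\mathbf P^1$ (Z. Ji and J. Xie [JX]). We know of no earlier uniform bound for general Cremona maps, even a conditional one.

Several of our tools are borrowed. Fibre powers were introduced into uniformity questions by L. Caporaso, J. Harris and B. Mazur [CHM]. They are used in [ZZ], as here, to make the discriminant term negligible. Minimal systems are in the spirit of Z. Chatzidakis and E. Hrushovski [CH]. Comparing the height of a point with those of a forward and a backward iterate goes back to [Sil91]; *cf.* [Xie] for rational maps. The proof of Proposition C is modelled on C. Hacon and J. McKernan's approach to the Sarkisov program [HM].

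### 1.5. Organization of the text

Section 2 introduces minimal systems and a notion of cycle that passes to quotients. Section 3 completes Step 1 and proves Proposition C. Theorem D is proved in Section 4. Section 5 contains our only use of Vojta's inequality, and Section 6 the proofs of Theorems A and B.

### 1.6. Notation

• Varieties are over $\overline{\mathbf Q}$ unless stated otherwise. Degrees and fields of definition of points refer to a fixed number field over which the data are defined. A sequence of points is *generic* if every proper closed subset contains only finitely many of its terms. Every dense set contains a generic sequence.

• Heights attached to ample divisors are normalized to be at least 1.

• We identify a $\mathbf Q$-Cartier $\mathbf Q$-divisor on a normal projective model of a field $F$ with its pull-backs, and speak of a *divisor of $F$*. It has an order $\operatorname{ord}_v$ along every divisorial valuation $v$.

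• On a normal projective variety, we write $D\succeq D'$ if the Weil $\mathbf Q$-divisor $D-D'$ is $\mathbf Q$-linearly equivalent to an effective one. For $\mathbf Q$-Cartier divisors, this implies $h_D\ge h_{D'}-O(1)$ outside a proper closed subset.

## 2. Minimal systems

In this section, we carry out the reductions of Step 1.

### 2.1. Definitions and classification

**Definition 2.1.** A *system* is a finitely generated extension $F$ of $\overline{\mathbf Q}$ with a $\overline{\mathbf Q}$-automorphism $\sigma$ of infinite order. Its *base* $E$ is the subfield of elements with finite orbit. It is algebraically closed in $F$. Replacing $\sigma$ by a power, we always assume that $\sigma$ is trivial on $E$. The *relative dimension* is $\operatorname{trdeg}(F/E)$.

A *modification* replaces $\sigma$ by a positive power and $F$ by $F\otimes_EE'$, with $E'/E$ finite. A *factor* is a subfield $F_1\supset\overline{\mathbf Q}$ with $\sigma F_1=F_1$ and $F_1\not\subset E$. The system is *minimal* if every factor of every modification has the same transcendence degree as $F$.

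We represent a system by a morphism $\pi\colon X\to B$ of smooth projective varieties and a birational map $f$ with $f^*=\sigma$. We denote by $S$ the geometric generic fibre and by $g$ the induced map of $S$.

Recall Casorati's criterion: if $u_1,\dots,u_r\in F$ are linearly independent over $E$, then $\det(\sigma^{aj}u_i)_{1\le i,j\le r}\ne0$ for every $a\ge1$.

**Lemma 2.2.**

*i) Some factor of some modification of $F$ is minimal, and its relative dimension is at most that of $F$.*

*ii) Let $x$ be the generic point of $S$, viewed as an $\overline F$-point. For $a\ge1$ and $t\in\mathbf Z$, the points $g^{t+aj}x$, $j\ge0$, are Zariski dense in $S_{\overline F}$.*

*Proof.* By the criterion, a factor $F_1$ is linearly disjoint from $E$ over $F_1\cap E$. Its relative dimension is therefore at most that of $F$, and its modifications embed in modifications of $F$. A factor of least transcendence degree, among all modifications, is thus minimal.

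For ii), apply the criterion to a basis of the sections of each multiple of an ample divisor. ∎

**Proposition 2.3.** *After a modification, a minimal system of relative dimension at most 2 has a model of one of the following types:*

*a) $S$ is a curve;*

*b) $S$ is an abelian surface and $g$ is a translation;*

*c) $g$ is loxodromic, $S$ has Kodaira dimension 0, and the family has maximal variation;*

*d) $g$ is loxodromic and $S$ is rational.*

Maximal variation means that $S$ is not birationally defined over a proper algebraically closed subfield of $\overline E$.

*Proof.* Suppose that $S$ is a surface. By minimality, no iterate of $g$ preserves a fibration onto a curve. According to [DF, Theorem 0.2], either $g$ is loxodromic, or an iterate lies in $\operatorname{Aut}^0$ of some model.

• In the second case, we may assume that $g$ generates a dense subgroup of a connected commutative group $G$. There is no nonconstant invariant function, so $G$ has an open orbit by Rosenlicht's theorem. This orbit is a $G$-torsor. A one-dimensional subgroup of $G$ would give an invariant fibration. Hence $G$ is an abelian surface.

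• In the first case, $S$ is rational, or $g$ is an automorphism of an abelian, K3 or Enriques surface (*cf.* [DF], [Can]). Suppose that such a minimal surface is defined over an algebraically closed field $E_0\subset\overline E$. In the K3 and Enriques cases, the automorphism group is discrete, so $g$ is defined over $E_0$.

In the abelian case, the linear part of $g$ is defined over $E_0$ and has no eigenvalue 1. So $g$ is conjugate to its linear part by a translation. In all three cases, we obtain a factor of transcendence degree at most $\operatorname{trdeg}(E_0)+2$. Minimality gives $E_0=\overline E$. ∎

### 2.2. Weak cycles

A cycle may meet the indeterminacy locus of a change of coordinates. We therefore allow bounded gaps.

**Definition 2.4.** A *weak cycle of gap at most $\ell$* is a periodic family $(y_t)_{t\in T}$ of points of $X(\overline{\mathbf Q})$ such that:

- $T\subset\mathbf Z$ is periodic, contains 0, and meets every interval of $\ell$ consecutive integers;
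- for $t<t'$ in $T$, the rational map $f^{t'-t}$ is regular at $y_t$ and sends it to $y_{t'}$.

A sequence of weak cycles is *generic* if its gaps and degrees are bounded and its points $y_0$ form a generic sequence in $X$.

The points of a weak cycle lie in one fibre of $\pi$ and have the same field of definition. If $t<t'$ and $f^{t-t'}$ is regular at $y_{t'}$, it sends $y_{t'}$ to $y_t$.

**Lemma 2.5.** *Let $f$ be a birational map of infinite order of a variety $X$ whose periodic points of degree at most $D$ are dense. Then every projective model $X_1$ of every factor of every modification carries a generic sequence of weak cycles.*

*Proof.* Replace $f$ by the relevant power, and let $B'\to B$ represent the extension of the base. Choose a dense open set $U\subset X$ on which the map to $B$ is regular, above which $B'\to B$ is finite étale, and such that the quotient map $\psi\colon U\times_BB'\to X_1$ is a smooth morphism.

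Let $Z_l$ be the closure of the set of points $x$ such that $x,f(x),\dots,f^l(x)$ are defined and lie outside $U$. These sets decrease, so $Z_l=Z_{l+1}$ for some $l$. Then $f$ maps $Z_l$ into itself wherever it is regular. Thus a cycle meeting $U$ never has $l+1$ consecutive points outside $U$.

Let $x\in U$ be periodic and choose $b'\in B'$ above its image in $B$. Write $(x_t)_{t\in\mathbf Z}$ for its cycle. Set $T=\{t:x_t\in U\}$ and $y_t=\psi(x_t,b')$. Regularity of a rational map descends along the flat morphism $\psi$, so $(y_t)$ is a weak cycle of gap at most $l+1$. It remains to let $x$ run through a generic sequence. ∎

**Lemma 2.6.** *Suppose that the relative dimension is 2. Let $\Sigma_i\subset X_{b_i}$ be the sets underlying a generic sequence of weak cycles. For every $\delta$, only finitely many $\Sigma_i$ lie on a curve of degree at most $\delta$.*

*Proof.* Suppose the contrary. After a diagonal extraction, the nonnegative indices $0=t_0<t_1<\cdots$ are each eventually independent of $i$. Each $\Sigma_i$ lies in the zero set of a nonzero section of a fixed ample bundle on the fibre. This is a determinantal condition on the points $f^{t_j}(y_0)$. Since the points $y_0$ are generic, the points $g^{t_j}x$ of Lemma 2.2 lie on a curve in $S_{\overline F}$.

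The $t_j$ have positive density. Hence there are an irreducible component $C$ and an integer $a\geq1$ such that $g^tx$ and $g^{t+a}x$ both lie on $C$ for infinitely many $t$. Then $g^a$ preserves $C$, contrary to Lemma 2.2 ii). ∎

## 3. Loxodromic maps

In this section, $S$ is a surface and $g$ is loxodromic. Let $H$ be ample on $X$ and set $H_n=\sigma^nH$. We use the same notation for the classes induced on $S$.

### 3.1. The Picard–Manin space

We recall some facts from [BFJ] and [Can]. Given a smooth projective model $Z$ of $S$, a class in the Picard–Manin space is written
$$\theta=\theta_Z-\sum_pm_pe_p,\qquad\sum_pm_p^2<\infty .$$
Here $p$ ranges over the points of $Z$, including the infinitely near ones, and $e_p$ is the total transform of the exceptional curve. The $m_p$ are the *multiplicities above $Z$*. If $\theta$ is nef, then $\theta_Z$ is nef, and $m_p\ge m_{p'}\ge0$ whenever $p'$ is infinitely near to $p$.

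There are a real number $\lambda>1$ and nef classes $\theta^\pm$ with
$$g^*\theta^\pm=\lambda^{\pm1}\theta^\pm,\qquad(\theta^\pm)^2=0,\qquad\theta^+\cdot\theta^-=1 .$$
As $m\to+\infty$, the class $\lambda^{-m}H_{\pm m}$ converges in norm to a positive multiple of $\theta^\pm$. In particular, $H_m\cdot H\asymp\lambda^{|m|}$.

**Lemma 3.1.** *For every $\kappa>0$, the class $H_m+H_{-m'}-\kappa H$ is big on $S$ when $m$ and $m'$ are large enough.*

*Proof.* The nef class $A=H_m+H_{-m'}$ satisfies $A^2\gg\lambda^{m+m'}$ and $A\cdot H\ll\lambda^m+\lambda^{m'}$. So $A^2>2\kappa\,A\cdot H$ for large $m,m'$, and Siu's criterion applies. ∎

### 3.2. Heights of cycles

Write $h=h_H$, and let $h_B$ be the height attached to an ample divisor $H_B$ on $B$. A divisor that is big on the generic fibre becomes big after adding a multiple of $\pi^*H_B$. Its height is therefore at least $-O(h_B\circ\pi)$ outside a proper closed subset.

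**Proposition 3.2.** *For a generic sequence of weak cycles $\Sigma_i\subset X_{b_i}$, we have $\max_{\Sigma_i}h=O(h_B(b_i))$.*

*Proof.* Suppose that $\max_{\Sigma_i}h/h_B(b_i)\to\infty$ along a subsequence. List each weak cycle as $(z_{i,j})_{j\in\mathbf Z}$, with $z_{i,0}$ of maximal height. After a diagonal extraction, the time $s_j$ from $z_{i,0}$ to $z_{i,j}$ is eventually independent of $i$, and $(z_{i,j})_i$ is eventually a generic sequence in an irreducible subvariety $W_j$.

Each $W_j$ dominates $B$, and $f^{s_{j'}-s_j}$ maps $W_j$ dominantly to $W_{j'}$ for $j<j'$. The variety $W_0$ is not generically finite over $B$, since $h(z_{i,0})/h_B(b_i)\to\infty$.

• Suppose that some $W_j$ equals $X$. Then all do. For large fixed $j$, Lemma 3.1 gives
$$h(z_{i,j})+h(z_{i,-j})\ge3h(z_{i,0})-O(h_B(b_i)),$$
which contradicts maximality.

• Otherwise, the $W_j$ with $j\le0$ are prime divisors, and the maps between them are birational. Let $C_j$ be the generic fibre of $W_j$. If $\deg C_j>2\deg C_0$, then $h(z_{i,j})\ge2h(z_{i,0})-O(h_B(b_i))$, which is impossible. Hence $\deg C_j\le\delta:=2\deg C_0$ for all $j\le0$.

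These curves are pairwise distinct. Indeed, if $f^a$ preserved $W_j$ for some $a\geq 1$, the points $y_0$ would lie in the closure of the union of the images of $W_j$ under $f^s$, $0\le s<a$. This contradicts their genericity.

Take $\kappa>2\delta$. Since the gaps are bounded, there are $m,m'$ as in Lemma 3.1 such that, for infinitely many $j\leq 0$, both $s_j+m$ and $s_j-m'$ belong to $\{s_{j'}:j'\le0\}$. For these $j$, the strict transform of $C_j$ has degree at most $2\delta-\kappa<0$ on $H_m+H_{-m'}-\kappa H$. But a big class is negative on only finitely many curves. ∎

### 3.3. A weak del Pezzo surface on the axis

For the rest of this section, $S$ is rational. Set $\mathcal C=\mathbf R_{>0}\,\theta^++\mathbf R_{>0}\,\theta^-$.

**Proposition 3.3.** *There exist a smooth projective model $Z$ of $S$ and $\theta\in\mathcal C$ such that $\theta=-K_Z-\sum_pm_pe_p$, with $m_p<1$ for every $p$.*

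*Proof.* Let $\theta\in\mathcal C$, with multiplicities $m_p$ above $S$. Call $t>0$ *admissible* if $K_{S'}+t\theta_{S'}$ is pseudo-effective on every smooth model $S'$. Let $S_t$ be the blow-up of $S$ at the finitely many points with $tm_p\ge1$. On higher models, $K+t\theta$ only acquires effective terms $(1-tm_p)e_p$. So admissibility can be tested on $S_t$.

On $S_t$, we have
$$(K+t\theta)^2\ge(K_S+t\theta_S)^2-t^2\sum_pm_p^2=t^2\theta^2+O(t).$$
Since $\theta^2>0$ and $\theta\cdot H>0$, large values of $t$ are admissible. Small values are not, because $S$ is rational. Rescale $\theta$ so that the least admissible value is 1. Then $K+\theta$ is pseudo-effective but not big on $S_1$.

If it is not nef, the cone theorem provides a $(-1)$-curve $C$ with $\theta\cdot C<1$, which we contract. Repeating this, we reach a smooth model $Z$ on which $P=K_Z+\theta_Z$ is nef with $P^2=0$. All multiplicities of $\theta$ above $Z$ are less than 1. If $P=0$, we are done.

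Suppose that $P\neq0$. The Hodge index theorem gives $K_Z\cdot P=-\theta_Z\cdot P<0$. By the cone theorem, some $K_Z$-negative extremal curve is orthogonal to $P$. If it is a $(-1)$-curve, we contract it and repeat the argument. Otherwise it is the fibre of a ruling, and it is proportional to $P$. Thus $P=\gamma\,\Phi$, where $\gamma>0$ and $\Phi$ is the fibre class of a rational fibration on $Z$.

We have $\theta\cdot\Phi=2$. For the fibre class $\Phi'$ of any other rational fibration, on any model,
$$\theta\cdot\Phi'-2=(K+\theta)\cdot\Phi'\ge P\cdot\Phi'\ge\gamma .$$
Since $\theta^\pm$ are nef, moving $\theta$ slightly in $\mathcal C$ multiplies all the numbers $\theta\cdot\Phi'$ by factors uniformly close to 1. So $\Phi$ is the unique rational fibration of least degree for every class near $\theta$.

If $P\ne0$ for all $\theta\in\mathcal C$, this minimizer is locally constant on $\mathcal C$, hence constant. As $g^*$ preserves $\mathcal C$, we get $g^*\Phi=\Phi$. This gives $\Phi\cdot\theta^\pm=0$, contrary to $\theta\cdot\Phi=2$. ∎

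We fix $Z$ and $\theta$ from now on. The divisor $-K_Z$ is nef and big, hence semiample. Choose a rational number $\eta>0$ with $m_p\le1-2\eta$ for all $p$. For a divisorial valuation $v$ of $S$, set
$$a(v)=\sum_p\operatorname{ord}_v(e_p),\qquad\mu(v)=\sum_pm_p\operatorname{ord}_v(e_p).$$
The number $a(v)$ is the discrepancy of $v$ over $Z$. For an integer $q\ge1$ and $t>0$, consider the vector space
$$V_{q,t}=\{s\in H^0(Z,-(q-1)K_Z):\ \operatorname{ord}_v(s)+a(v)+1>t\mu(v)\ \text{for all }v\}.$$

**Lemma 3.4.** *There exist $q$, a number $t_0\in\,]0,q[$ and a space $V$ of dimension $r\ge2$ such that $V_{q,t}=V$ for $t_0<t<q$.*

*Proof.* Set $n_p=\lfloor qm_p\rfloor$. A section $s$ of $-(q-1)K_Z-\sum n_pe_p$ satisfies $\operatorname{ord}_v(s)+a(v)\ge q\mu(v)$, so it belongs to $V_{q,q}$. By Riemann–Roch,
$$\dim V_{q,q}\ge\frac{q(q-1)}2K_Z^2-\sum_p\frac{n_p(n_p+1)}2\ge\Big(\frac{\theta^2}2-o(1)\Big)q^2 .$$
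Here $\sum n_p=o(q^2)$ by dominated convergence, since $n_p\le q^2m_p^2$. Take $q$ large. The finite-dimensional spaces $V_{q,t}$ decrease and stabilize as $t$ increases to $q$, and they contain $V_{q,q}$. ∎

## 4. Lower bound for the relative canonical class

In this section, we prove Theorem D. A divisor or a valuation is *horizontal* if it dominates the base, and *vertical* otherwise.

### 4.1. Determinants along an orbit

Consider a system of relative dimension 2, and suppose that $\pi\colon Y\to B$ is a semistable model with function fields $F/E$. For a semiample divisor $M$ of $F$, set $M_n=\sigma^nM$ and
$$V(M)=\{\omega\in\Omega^2_{F/E}:\ \operatorname{ord}_v\omega+\operatorname{ord}_vM>-1\ \text{for all horizontal }v\}.$$
This is the space of sections of $K+\lceil M\rceil$ on a log resolution of the generic fibre. Let $\omega_1,\dots,\omega_r$ be a basis. For $I=(n_1,\dots,n_r)$, set
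$$\delta_I=\det(\sigma^{n_j}\omega_i)_{i,j}.$$
It is a rational section of $\omega_{Y/B}^{\otimes r}$.

**Lemma 4.1.** *Let $\mathcal N\subset\mathbf Z$ be a finite set such that $M_n$ is defined on $Y$ for $n\in\mathcal N$. Let $A$ be a big $\mathbf Q$-divisor on $B$. There is a $\mathbf Q$-divisor $\Lambda\succeq-A$ on $B$ such that, for all $I\in\mathcal N^r$ with $\delta_I\ne0$, the vertical part of $\operatorname{div}\delta_I+\sum_{n\in I}M_n$ is at least $\pi^*\Lambda$.*

*Proof.* Choose a nonzero reduced divisor $T$ on $B$ whose preimage contains the vertical parts of the $M_n$. (If $B$ is a point, there is nothing to prove.) Choose $u\in E$ of order 1 along each component of $T$. Choose $e$ so large that $A-rT/e$ is big.

Let $\tau\colon B'\to B$ be a smooth projective model of $E'=E(u^{1/e})$. Let $\pi'\colon Y'\to B'$ be a smooth projective model of $F\otimes_EE'$ on which $M$ is defined and has simple normal crossing support. The sheaf
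$$\mathcal F=\pi'_*\mathcal O(K_{Y'/B'}+\lceil M\rceil)$$
has generic stalk $V(M)\otimes_EE'$. By weak positivity, the divisor $\Lambda'$ of $\omega_1\wedge\dots\wedge\omega_r$ in $\det\mathcal F$ is pseudo-effective.

Let $P$ be a vertical prime divisor of $Y$. By flatness, it dominates a prime divisor $Q$ of $B$. Let $Q'$ be a prime divisor of $B'$ dominating $Q$, with ramification index $e'$. Let $\beta$ be a local generator of $\omega_{B'}$ at $Q'$.

Since the fibres are reduced, $\pi$ is smooth at the generic point of $P$. A component of $P\times_QQ'$ therefore defines a divisorial valuation $v$ that restricts to $\operatorname{ord}_{Q'}$ on $E'$ and to $e'\operatorname{ord}_P$ on $F$. It satisfies $\operatorname{ord}_v(\omega\wedge\beta)=e'\operatorname{ord}_P\omega$ for $\omega\in\Omega^2_{F/E}$.

Let $\omega'$ be a local section of $\mathcal F$ at $Q'$. The pair $(Y',\lceil M\rceil-M)$ is klt, and $v\circ\sigma^n$ is centred above the generic point of $Q'$. Hence
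$$\operatorname{ord}_v(\sigma^n\omega'\wedge\beta)+\operatorname{ord}_vM_n>-1 .$$
If $Q\not\subset T$, the left-hand side is an integer, so it is nonnegative. Expanding the determinant in a local basis of $\mathcal F$, we obtain
$$e'\operatorname{ord}_P\Big(\operatorname{div}\delta_I+\sum_{n\in I}M_n\Big)\ge\operatorname{ord}_{Q'}\Lambda'-r\operatorname{ord}_QT .$$
Multiply by the degree of $Q'$ over $Q$ and sum over $Q'$. When $Q\subset T$, there is a single $Q'$, of degree 1. The divisor $\Lambda=(\tau_*\Lambda'-rT)/e$ thus satisfies the required inequality, and $\Lambda+A$ is big. ∎

### 4.2. The rational case

Consider a minimal system of type d), with $Z$, $\theta$, $\eta$, $q$, $t_0$ and $V$ as in Section 3.3. Since $-K_Z$ is big, there is an effective divisor $\Delta_0$ on $Z$ such that every rational class near $-K_Z$ is represented by a $\mathbf Q$-divisor between 0 and $\Delta_0$.

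After a finite extension of $E$, the surface $Z$, the space $V$ and the components of $\Delta_0$ are defined over $E$. We choose $X$ with generic fibre $Z$, and extend $\Delta_0$ to $X$ by closure. We fix $\omega_0\in\Omega^2_{F/E}$ with $K_Z=\operatorname{div}\omega_0$.

A base point free multiple of $-K_Z$ defines a rational map from $X$ to a projective space. It yields a semiample divisor $G$ of $F$ that restricts to $-K_Z$. We take $H$ ample enough that
$$H\succeq G,\qquad H\succeq\Delta_0,\qquad H\succeq\pi^*H_B .$$

View a basis $s_1,\dots,s_r$ of $V$ as rational functions, and form the determinants $\delta_I$ with $\omega_i=s_i\omega_0$. A *cross-ratio* is a function
$$\chi=\frac{\delta_I\,\delta_J}{\delta_{I'}\,\delta_{J'}}\in F^\times,$$
where the four determinants are nonzero and $I\cup J=I'\cup J'$ as multisets.

**Lemma 4.2.** *The set of cross-ratios contains a transcendence basis of $F$ over $\overline{\mathbf Q}$.*

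*Proof.* The cross-ratios generate a $\sigma$-stable field. By minimality, it suffices to show that they do not all lie in $E$. Suppose that they do.

Set $\xi_n=[\sigma^ns_1:\dots:\sigma^ns_r]\in\mathbf P^{r-1}(F)$. By Lemma 2.2 ii), these points do not lie in a finite union of hyperplanes. So $r+1$ of them form a projective frame. The nonzero ratios of coordinates of $\xi_n$ in this frame are cross-ratios. Hence $\xi_n=\Psi c_n$, with a fixed $\Psi\in\mathrm{GL}_r(F)$ and $c_n\in\mathbf P^{r-1}(E)$.

The functions $\sigma^n(s_1/s_2)$, $n\in\mathbf Z$, then have polar divisors of bounded degree on $Z$. The nonzero nef class of the pencil $s_1/s_2$ is therefore orthogonal to $\theta^+$ and $\theta^-$. This contradicts the Hodge index theorem. ∎

**Lemma 4.3.** *For every small rational $\rho>0$, there is a divisor $\Theta\sim_{\mathbf Q}\alpha H_m+\alpha'H_{-m}$ of $F$, with $\alpha,\alpha'\in\mathbf Q_{>0}$ and $\alpha+\alpha'\le\rho$, whose restriction to $S$ is $-K_Z-\Gamma$, where*
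$$\Gamma=\Delta+\sum_pn_pe_p,\qquad0\le\Delta\le\rho\Delta_0,\qquad n_p\ge0,\qquad|n_p-m_p|\le\rho .$$

*Proof.* For large $m$, we may choose $\alpha,\alpha'=O(\lambda^{-m})$ so that $\alpha H_m+\alpha'H_{-m}$ is arbitrarily close to $(1-\rho/2)\theta$. Its multiplicities $n_p$ are then as required. The difference between $-K_Z$ and its trace on $Z$ is $\rho/2$ times a rational class close to $-K_Z$, which provides $\Delta$. Finally, numerical and linear equivalence agree on rational surfaces. ∎

**Theorem 4.4.** *There exists $c>0$ such that, for every $\varepsilon>0$, there are a semistable model $Y\to B'$ and finitely many rationals $\varepsilon_n\ge0$ with $\sum\varepsilon_n\le\varepsilon$ and*
$$K_{Y/B'}+\sum_n\varepsilon_nH_n\succeq cH .$$

*Proof.* Fix cross-ratios $\chi_1,\dots,\chi_s$ forming a transcendence basis, and let $\mathcal N$ be the finite set of indices that they involve. On a model where they are morphisms to $\mathbf P^1$, the sum of their polar divisors is big. So there is a rational number $c_0>0$ with
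$$\sum_j(\chi_j)_\infty\succeq c_0H.\tag{1}$$

Choose a rational $t\in\,]t_0,q[$ close to $q$, then a small $\rho\le\eta$. Take $\Theta$ and $\Gamma$ from Lemma 4.3, and set
$$M=t\Theta+(q-t)G .$$
Both $\Theta$ and $M$ are semiample, and $M$ restricts to $-qK_Z-t\Gamma$ on $S$.

• *The spaces $V(\Theta)$ and $V(M)$.* The log canonical threshold of $\Delta_0$ is positive. Hence there is a constant $C_0$, independent of $t$ and $\rho$, such that, for every horizontal $v$,
$$|\operatorname{ord}_v\Gamma-\mu(v)|\le C_0\rho\,(a(v)+1),\tag{2}$$
$$0\le\operatorname{ord}_v\Gamma\le(1-\eta)\,a(v)+\rho\operatorname{ord}_v\Delta_0 .\tag{3}$$

We have $\operatorname{ord}_v\omega_0+\operatorname{ord}_v\Theta=a(v)-\operatorname{ord}_v\Gamma$, which exceeds $-1$ for small $\rho$ by (2). If $u\omega_0\in V(\Theta)$, then $u$ has no pole on $Z$. Thus $V(\Theta)=E\omega_0$.

Similarly, $V(M)$ consists of the forms $u\omega_0$, where $u\in H^0(Z,-(q-1)K_Z)$ satisfies
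$$\operatorname{ord}_v(u)+a(v)+1>t\operatorname{ord}_v\Gamma\quad\text{for all }v .$$
Here $\operatorname{ord}_v(u)\ge0$ is the order of $u$ as a section. By (2), the space of such $u$ contains $V_{q,\,t/(1-qC_0\rho)}$ and is contained in $V_{q,\,t/(1+qC_0\rho)}$. For small $\rho$, Lemma 3.4 gives $V(M)=V\omega_0$.

• *The exceptional divisors.* Choose a semistable model $\pi\colon Y\to B'$ on which the $\chi_j$ are morphisms and on which $H$ and the divisors $H_n$, $H_{n\pm m}$, $\sigma^nG$ and $\sigma^n\Delta_0$, for $n\in\mathcal N$, are defined. Write $K=K_{Y/B'}$ and
$$R_n=\sum_{P\text{ horizontal}}a(\operatorname{ord}_P\circ\,\sigma^n)\,P .$$
Apply Lemma 4.1 to $\Theta$ with $A=\rho H_B$, and use (3) for the horizontal part. We get
$$\operatorname{div}(\sigma^n\omega_0)+\Theta_n\ge\eta R_n-\rho\,\sigma^n\Delta_0+\pi^*\Lambda_0,\qquad\Lambda_0\succeq-\rho H_B .$$
It follows that
$$\eta R_n\preceq K+\Theta_n+2\rho H_n.\tag{4}$$

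• *The cross-ratios.* Let $\chi=\delta_I\delta_J/\delta_{I'}\delta_{J'}$ be one of the $\chi_j$. The sums below run over the $2r$ elements of $I\cup J$. By Lemma 4.1 applied to $M$, and by (3), the two divisors
$$\operatorname{div}(\delta_I\delta_J)+\sum_nM_n\qquad\text{and}\qquad\operatorname{div}(\delta_{I'}\delta_{J'})+\sum_nM_n$$
have the common lower bound
$$2\pi^*\Lambda-q\sum_n(R_n+\rho\,\sigma^n\Delta_0),\qquad\Lambda\succeq-\rho H_B .$$
Their difference is $\operatorname{div}\chi$. So $(\chi)_\infty$ is at most the second divisor minus this lower bound, which gives
$$(\chi)_\infty\preceq\sum_n\big(K+M_n+qR_n+(q+1)\rho H_n\big).$$

Now substitute (4), together with $M_n\preceq q\Theta_n+(q-t)H_n$ and $\Theta_n\sim_{\mathbf Q}\alpha H_{n+m}+\alpha'H_{n-m}$. Summing over the $\chi_j$ and using (1), we obtain
$$c_0H\preceq2rs\Big(1+\frac q\eta\Big)K+\sum_n\varepsilon'_nH_n,\qquad\varepsilon'_n\ge0,\qquad\sum_n\varepsilon'_n=O(q-t+\rho).$$
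The coefficient of $K$ and the implied constant do not depend on $t$ or $\rho$. Dividing by this coefficient proves the theorem. ∎

### 4.3. Kodaira dimension zero

Here the required bound is classical and involves no dynamics.

**Proposition 4.5.** *Let $X\to B$ be a family of surfaces of Kodaira dimension 0 with maximal variation and $\dim B\ge1$. On every semistable model, we have $K_{Y/B'}\succeq c\,\pi^*H_B$ for some $c>0$.*

*Proof.* By [Kaw, Theorem 1.1], for a family of maximal variation whose generic fibre has a good minimal model, $\det\pi_*\omega_{Y/B'}^{\otimes m}$ is big for some $m$. The theorem applies to $Y$ since its singularities are canonical. Here the direct image has rank 1. As $\pi$ is flat, the pull-back of its determinant injects into $\omega_{Y/B'}^{\otimes m}$. ∎

## 5. From geometry to heights

In this section, $X\to B$ is a morphism of projective varieties whose generic fibre is a geometrically integral surface.

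**Definition 5.1.** A sequence of finite sets $\Sigma_i\subset X_{b_i}(\overline{\mathbf Q})$ is *crowded* if $(b_i)$ is generic in $B$ and:

i) the degrees are bounded, and all points of $\Sigma_i$ are rational over the field of definition of one of them;

ii) $\max_{\Sigma_i}h=O(h_B(b_i))$;

iii) for every $\delta$, only finitely many $\Sigma_i$ lie on a curve of degree at most $\delta$.

By Northcott's theorem, these conditions imply $h_B(b_i)\to\infty$. In particular, $\dim B\ge1$.

Let $Y\to B'$ be a semistable model and choose $b'_i\in B'$ above $b_i$. Outside a fixed proper closed subset of $X$, the points of $\Sigma_i$ lift uniquely to $Y_{b'_i}$. We identify them with their lifts.

**Proposition 5.2.** *Let $(\Sigma_i)$ be crowded, let $Y\to B'$ be a semistable model, and let $c>0$. There is no dense open set $U\subset X$ such that, for all large $i$,*
$$h_{K_{Y/B'}}(y)\ge c\,h_B(b_i)\qquad\text{for every }y\in\Sigma_i\cap U .$$

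*Proof.* Suppose that $U$ exists. Let $L_i$ be the field generated by $\Sigma_i$ and $b'_i$. It has bounded degree and is generated by two points of height $O(h_B(b_i))$. The discriminant inequality [Sil84, Theorem 2] gives $d(L_i)=O(h_B(b_i))$.

Let $W$ be a resolution of the irreducible variety $Y^N_{B'}$, with projections $p_j$ to $Y$ and $p$ to $B'$. Since $Y^N_{B'}$ has canonical singularities,
$$K_W\succeq\sum_{j=1}^Np_j^*K_{Y/B'}+p^*K_{B'} .$$
Outside a proper closed subset, an ample height on $W$ is $O_N(h_B(b_i))$ on $\Sigma_i^N$. Apply Vojta's inequality with $\varepsilon$ small in terms of $N$. We obtain a proper closed subset $Z_N\subset Y^N_{B'}$ such that, for large $i$ and $(y_1,\dots,y_N)\in\Sigma_i^N\setminus Z_N$,
$$\sum_{j=1}^Nh_{K_{Y/B'}}(y_j)\le C_1\,h_B(b_i).$$
The constant $C_1$ accounts for $d(L_i)$, $h_{K_{B'}}(b'_i)$ and the error terms, and can be taken independent of $N$.

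Take $N>C_1/c$. For large $i$, the set $(\Sigma_i\cap U)^N$ then lies in $Z_N$. It is therefore contained in the zero set of a nonzero element of $H^0(X_{b_i},\delta H)^{\otimes N}$, with $\delta$ independent of $i$.

By condition iii), evaluation on $\Sigma_i\cap U$ is injective on $H^0(X_{b_i},\delta H)$ for large $i$. Its $N$-th tensor power is then injective as well, a contradiction. ∎

## 6. Back to periodic points

In this final section, we put the three steps together.

**Theorem 6.1.** *Let $f$ be a birational map of infinite order of a variety over $\overline{\mathbf Q}$, and suppose that the associated system has relative dimension at most 2. For every $D$, the periodic points of $f$ of degree at most $D$ are not Zariski dense.*

*Proof.* Suppose that they are dense. By Lemmas 2.2 and 2.5, there is a minimal system of relative dimension at most 2 such that every projective model of every modification carries a generic sequence of weak cycles $\Sigma_i\subset X_{b_i}$. We go through the types of Proposition 2.3.

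• *Type a).* Over a dense open subset of $B$, the map $f$ is an automorphism of a family of curves of genus 0 or 1.

In genus 0, $f_{b_i}$ has a periodic point that is not fixed, for large $i$, so it has finite order. The ratio of its eigenvalues is a root of unity of bounded degree, so this order is bounded. In genus 1, $f_{b_i}^{12}$ is the translation by a torsion point of bounded degree, whose order is bounded by Merel's theorem [Mer]. Since $(b_i)$ is generic, $f$ has finite order, a contradiction.

• *Type b).* After a finite extension and restriction to a dense open subset of $B$, the family is the pull-back of an abelian scheme $\mathcal A\to B_0$ of maximal variation, by a dominant map $B\to B_0$. The map $f$ is the translation by a section $a$.

The points $a(b_i)$ are torsion. Consider the finite subgroups that they generate in the fibres of $\mathcal A$. They satisfy condition i) of Definition 5.1. They satisfy ii), because the Néron–Tate height differs from a Weil height by $O(h_{B_0})$ [Sil83]. They satisfy iii) by Lemma 2.6, because $\Sigma_i$ lies in a translate of the subgroup. They thus form a crowded sequence, and Propositions 4.5 and 5.2 contradict each other.

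• *Type c).* The sequence $(\Sigma_i)$ is crowded by Lemma 2.6 and Proposition 3.2. We conclude in the same way.

• *Type d).* Take the model $X$ of Section 4.2. The sequence $(\Sigma_i)$ is again crowded. Let $\ell$ bound its gaps.

Fix $n\in\mathbf Z$. For $y\in\Sigma_i$ outside a proper closed subset depending on $n$, we have $f^n(y)=f^j(y')$ with $y'\in\Sigma_i$ and $0\le j<\ell$. Hence
$$h(f^n(y))\le C_2\,h_B(b_i),$$
with $C_2$ independent of $n$.

Apply Theorem 4.4 with $\varepsilon=c/(2C_2)$, and recall that $H\succeq\pi^*H_B$. For $y\in\Sigma_i$ outside a fixed proper closed subset, we obtain
$$h_{K_{Y/B'}}(y)\ge c\,h(y)-\sum_n\varepsilon_n\,h(f^n(y))-O(1)\ge\frac c2\,h_B(b_i)-O(1).$$
Since $h_B(b_i)\to\infty$, this contradicts Proposition 5.2. ∎

**Theorem 6.2.** *In the setting of Theorem B, the cycles formed by points of degree at most $D$ have bounded length.*

*Proof.* Let $P_N$ be the union of those cycles that have length at least $N$. Suppose that no $P_N$ is empty. Their closures decrease, so they stabilize to a nonempty closed set.

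Since $f(P_N)=P_N$, the map $f$ permutes the generic points of this closed set. An iterate therefore induces a dominant self-map of one of its irreducible components $X$. Every $P_N\cap X$ is dense in $X$. So this self-map has infinite order, and its periodic points of degree at most $D$ are dense.

The generic fibre of $X$ over its image in $B$ has positive dimension, since the order is infinite. It is thus a whole fibre of $\mathcal S$, or a curve in a fibre that no iterate of $f$ contracts. In both cases, the self-map of $X$ is birational and has relative dimension at most 2. This contradicts Theorem 6.1. ∎

**Corollary 6.3.** *Theorem A holds.*

*Proof.* For each $e\le d$, the triples of coprime forms of degree $e$ that define a birational map of $\mathbf P^2$ form a constructible set over $\mathbf Q$. Decompose it into finitely many locally closed subvarieties $B$. Apply Theorem 6.2 to each $\mathbf P^2\times B$, taking for $U$ the complement of the common zeros of the three forms. ∎

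## References

[AK] D. Abramovich and K. Karu, *Weak semistable reduction in characteristic 0*, Invent. Math. 139 (2000).

[BFJ] S. Boucksom, C. Favre and M. Jonsson, *Degree growth of meromorphic surface maps*, Duke Math. J. 141 (2008).

[Can] S. Cantat, *Sur les groupes de transformations birationnelles des surfaces*, Ann. of Math. 174 (2011).

[CH] Z. Chatzidakis and E. Hrushovski, *Difference fields and descent in algebraic dynamics, I*, J. Inst. Math. Jussieu 7 (2008).

[CHM] L. Caporaso, J. Harris and B. Mazur, *Uniformity of rational points*, J. Amer. Math. Soc. 10 (1997).

[DF] J. Diller and C. Favre, *Dynamics of bimeromorphic maps of surfaces*, Amer. J. Math. 123 (2001).

[Fak] N. Fakhruddin, *Boundedness results for periodic points on algebraic varieties*, Proc. Indian Acad. Sci. Math. Sci. 111 (2001).

[HM] C. Hacon and J. McKernan, *The Sarkisov program*, J. Algebraic Geom. 22 (2013).

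[Ing] P. Ingram, *Canonical heights for Hénon maps*, Proc. London Math. Soc. 108 (2014).

[JX] Z. Ji and J. Xie, *Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation*, arXiv:2607.12561.

[Kaw] Y. Kawamata, *Minimal models and the Kodaira dimension of algebraic fiber spaces*, J. Reine Angew. Math. 363 (1985).

[Loo] N. Looper, *The uniform boundedness and dynamical Lang conjectures for polynomials*, preprint, 2021.

[LY] N. Looper and J. W. Yap, *Uniform boundedness of small points on abelian varieties over function fields*, arXiv:2603.23396.

[Mer] L. Merel, *Bornes pour la torsion des courbes elliptiques sur les corps de nombres*, Invent. Math. 124 (1996).

[MS] P. Morton and J. Silverman, *Rational periodic points of rational functions*, Internat. Math. Res. Notices (1994).

[OAI] OpenAI, preprint on Vojta's height inequality, 2026; cited here through [ZZ].

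[Sil83] J. Silverman, *Heights and the specialization map for families of abelian varieties*, J. Reine Angew. Math. 342 (1983).

[Sil84] J. Silverman, *Lower bounds for height functions*, Duke Math. J. 51 (1984).

[Sil91] J. Silverman, *Rational points on K3 surfaces: a new canonical height*, Invent. Math. 105 (1991).

[Vie] E. Viehweg, *Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces*, Adv. Stud. Pure Math. 1 (1983).

[Voj] P. Vojta, *A more general abc conjecture*, Internat. Math. Res. Notices (1998).

[Wha] J. P. Whang, *On periodic orbits of polynomial maps*, preprint, 2023.

[Xie] J. Xie, *Algebraic dynamics and recursive inequalities*, preprint, 2024.

[ZZ] L. Zhang and W. Zhang, *Bourgain's conjecture for the two-torus via Vojta's height inequality*, arXiv:2612.21341.
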